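\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Hy}{\mathbf{H}^{2}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\title{Finite time blowup for Schr\"odinger maps and Landau--Lifshitz flows into the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:} We prove that smooth, finite energy Schr\"odinger maps from $\R^{d}$ to the hyperbolic plane can blow up in finite time in every dimension $d \geq 3$. When $3 \leq d \leq 9$ the critical Besov norm can stay bounded, and the blowup survives a small amount of damping. Thus the Eells--Sampson theorem fails for the weakly damped Landau--Lifshitz flow. We also show that this flow is globally regular when the damping exceeds $1 - \frac{2}{d}$.

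\section{Introduction}
The subject of this paper is the initial value problem
\begin{equation}\label{1.1}
\aligned
\partial_{t} \phi &= i \tau(\phi), \qquad \tau(\phi) = \Delta \phi + \frac{i}{\im \phi} \sum_{m = 1}^{d} (\partial_{m} \phi)^{2}, \\
\phi(0) &= \phi_{0},
\endaligned
\end{equation}
for Schr\"odinger maps from $\R^{d}$, $d \geq 3$, to the hyperbolic plane. Here $\Hy = \{ \phi \in \C : \im \phi > 0 \}$ carries the metric $(\im \phi)^{-2} |d\phi|^{2}$, and $\tau$ is the tension field.

For $Q \in \Hy$ let
\begin{equation}
H_{Q}^{\infty} = \{ f : \R^{d} \rightarrow \Hy : f - Q \in H^{k}(\R^{d}) \text{ for all } k \}.
\end{equation}
In the natural orthonormal frame, the derivative of $\phi$ is
\begin{equation}
\psi_{x} = (\psi_{1}, ..., \psi_{d}) = \frac{\nabla \phi}{\im \phi},
\end{equation}
and the conserved energy is $\int |\psi_{x}|^{2} dx$. The equation is invariant under
\begin{equation}\label{1.4}
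\phi(t,x) \mapsto \phi(\lambda^{2} t, \lambda x),
\end{equation}
so the critical space is $\dot{H}^{d/2}$ and the energy is supercritical for $d \geq 3$. Data that is small in the critical space is well understood, whatever the curvature of the target.

\begin{theorem}[Small data]\label{t1.1}
Let $d \geq 2$, let $N$ be a compact K\"ahler manifold embedded in a Euclidean space, and let $Q \in N$. If $\phi_{0} - Q \in H^{k}$ for all $k$ and $\| \phi_{0} - Q \|_{\dot{H}^{d/2}}$ is small enough, then the Schr\"odinger map into $N$ with data $\phi_{0}$ is global and smooth.
\end{theorem}

For the sphere this is due to \cite{BIK} and \cite{BIKT}, and for general targets to \cite{Li1} and \cite{Li2}. Dodson \cite{D} showed that for the sphere and $d \geq 3$ it suffices that the $\dot{B}_{2, \infty}^{d/2}$ norm be small, depending on the $\dot{H}^{d/2}$ norm. See \cite{DM} for $d = 2$ and general targets.

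For large data the geometry matters. Maps from $\R^{2}$ to the sphere can blow up by concentrating a harmonic map, see \cite{MRR} and \cite{P}. The hyperbolic plane is the defocusing target. It admits no nonconstant harmonic spheres, and when $d = 2$ equivariant solutions of any energy are global \cite{BIKT2}. By the theorem of Eells and Sampson \cite{ES}, nonpositive curvature also rules out singularities of the harmonic map heat flow in all dimensions. It is natural to ask whether it does the same for $(\ref{1.1})$. The explicit singular solutions of \cite{QD} do not decide this, since their energy is infinite.

We show that the answer is no in every supercritical dimension. Given an integer $3 \leq n \leq d$, set
\begin{equation}
\Gamma = \{ 0 \} \ \text{ if } n = d, \qquad \Gamma = \{ x_{1} = \cdots = x_{n - 1} = 0, \ |x| = 1 \} \ \text{ if } n < d.
\end{equation}

\begin{theorem}[Blowup for Schr\"odinger maps]\label{t1.2}
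Let $d \geq 3$, $3 \leq n \leq \min(d, 9)$, and $Q \in \Hy$. There exist $T, \gamma \in (0, \infty)$ and a solution $\phi \in C^{\infty}([0, T); H_{Q}^{\infty})$ of $(\ref{1.1})$ such that, as $t \nearrow T$,
\begin{equation}\label{1.6}
\aligned
\| \psi_{x}(t) \|_{L^{\infty}} &\sim (T - t)^{-1/2}, \\
\operatorname{dist}_{\Hy}(\phi(t,x), Q) &= \gamma |\log(T - t)| + O(1) \quad \text{for } x \in \Gamma.
\endaligned
\end{equation}
Away from $\Gamma$ the solution extends smoothly to $t = T$. If $n = d$, then also
\begin{equation}\label{1.7}
\sup_{0 \leq t < T} \ \sup_{j} \ 2^{j(\frac{d - 2}{2})} \| P_{j} \psi_{x}(t) \|_{L^{2}} < \infty,
\end{equation}
where $P_{j}$ is the Littlewood--Paley projection.
\end{theorem}

By $(\ref{1.4})$, blowup therefore occurs for data of arbitrarily small energy, and for data arbitrarily close to $Q$ in $H^{\sigma}$ for any $\sigma < \frac{d}{2}$. The quantity in $(\ref{1.7})$ is the analogue of the critical Besov norm that is assumed small in \cite{D}. A bound on it does not imply regularity, even for the defocusing target.

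The heat flow and $(\ref{1.1})$ are joined by the Landau--Lifshitz flows
\begin{equation}\label{1.8}
\partial_{t} \phi = \zeta \tau(\phi), \qquad \zeta = \alpha + i \sqrt{1 - \alpha^{2}}, \qquad 0 \leq \alpha \leq 1,
\end{equation}
which are parabolic when the damping $\alpha$ is positive. Our second result shows that global regularity is lost strictly inside the parabolic range.

\begin{theorem}[The damped flow]\label{t1.3}
Let $d \geq 3$ and $Q \in \Hy$.

(a) If $\alpha > 1 - \frac{2}{d}$, then $(\ref{1.8})$ has a global smooth solution for every $\phi_{0} \in H_{Q}^{\infty}$.

(b) If $d \leq 9$, there is $\alpha_{0} > 0$ with the following property. For each $0 < \alpha < \alpha_{0}$ there is a smooth radial $\phi_{0}$, equal to $Q$ outside a ball, whose solution is smooth on $[0, 1)$ and satisfies $\| \psi_{x}(t) \|_{L^{\infty}} \sim (1 - t)^{-1/2}$ as $t \nearrow 1$.
\end{theorem}

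\textbf{Remark:} Composition with a totally geodesic holomorphic immersion preserves $(\ref{1.8})$. So blowup also occurs for maps into any closed oriented hyperbolic surface, and into any manifold quotient of a bounded symmetric domain. We make no claim about stability, about the optimal value of $\alpha_{0}$, or about $d = 2$.

Blowup for supercritical defocusing Schr\"odinger equations with a power nonlinearity was discovered in \cite{MRRS}; see also \cite{OA}. For wave maps, \cite{CST}, \cite{DG} and \cite{W} construct negatively curved targets that admit self-similar blowup in high dimensions. Self-similar Schr\"odinger maps into positively curved targets are studied in \cite{GSZ}.

Our starting point is that $(\ref{1.1})$ contains a focusing equation. The map $\phi = -t + i e^{-v(x)}$, which slides along horocycles, solves $(\ref{1.1})$ exactly when
\begin{equation}\label{1.9}
\Delta v + e^{v} = 0.
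\end{equation}
In dimensions $3$ to $9$ the regular radial solutions of $(\ref{1.9})$ oscillate around the singular one \cite{JL}. In section $2$ we use this oscillation to construct solutions that are self-similar up to a hyperbolic isometry of the target. Matching arguments of this kind are known for parabolic equations, see \cite{ET}, \cite{CRS} and \cite{NWZ}. Here the profile must also be free of a rapidly oscillating tail. This imposes two real conditions, and the speed $\gamma$ of the isometry supplies the second parameter.

In sections $3$ and $4$ we place the profile along $\Gamma$, correct it to infinite order, and solve backward from the singular time. Backward constructions go back to \cite{M} and \cite{BW}, and the idea of placing a lower dimensional singularity along a sphere comes from \cite{R}. Section $5$ treats the damped flow.

\section{Self-similar solutions}
Fix $3 \leq n \leq 9$, and put $\kappa = n - 2$ and $s = T - t$. We look for a solution of $(\ref{1.8})$ on $\R^{n}$ of the form
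\begin{equation}\label{2.1}
\Phi(s, z) = s^{\gamma} \varphi(y), \qquad y = |z| / \sqrt{s}, \qquad z \in \R^{n}.
\end{equation}
Note that multiplication by $s^{\gamma}$ is an isometry of $\Hy$. Let
\[
q = \frac{\varphi'}{\im \varphi}, \qquad K = \frac{\gamma \varphi}{\im \varphi} = \Omega + i \gamma.
\]
Since $\tau(\phi) / \im \phi = \sum_{m} (\partial_{m} + i \re \psi_{m}) \psi_{m}$, the equation becomes
\begin{equation}\label{2.2}
q' + \frac{n - 1}{y} q + i (\re q) q = \bar{\zeta} \Big( \frac{y}{2} q - K \Big), \qquad \Omega' = \im (K \bar{q}).
\end{equation}
Conversely, a solution of $(\ref{2.2})$ on $[0, \infty)$ with $\gamma > 0$ gives the profile
\begin{equation}\label{2.3}
\varphi(y) = \gamma^{-1} K(y) \exp \int_{0}^{y} \im q.
\end{equation}
When $\zeta = i$, the singular Schr\"odinger map $2 \kappa s + i |z|^{2}$ gives the explicit solution
\begin{equation}\label{2.4}
\gamma = 1, \qquad q = 2i/y, \qquad \Omega = 2 \kappa / y^{2}.
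\end{equation}
We say that a function of $y$ is \emph{smooth at infinity} if it is a $C^{\infty}$ function of $y^{-2} \in [0, 1]$.

\begin{theorem}[Profiles]\label{t2.1}
There is $\alpha_{0} > 0$ such that for each $0 \leq \alpha < \alpha_{0}$, and some $\gamma \in (\frac{1}{2}, \frac{3}{2})$, $(\ref{2.2})$ has a real analytic solution on $\R$ with $q$ odd and $\Omega$ even, such that $yq$ and $\Omega$ are smooth at infinity and $\im (yq) \rightarrow 2 \gamma$.
\end{theorem}

The profile is not trivial, since $n q'(0) = -\bar{\zeta} K(0) \neq 0$. We will match two families of solutions at $y = 1$, both close to $(\ref{2.4})$ there. Write $\Lambda = y \partial_{y}$.

\begin{lemma}[Exterior solutions]\label{l2.2}
For real $(a, \gamma)$ near $(0, 1)$ and small $\alpha \geq 0$, $(\ref{2.2})$ has a solution on $[1, \infty)$ with the following properties.

(i) $yq$ and $\Omega$ are smooth at infinity, with limits $2(a + i \gamma)$ and $a$. Their asymptotic expansions may be differentiated in $a$ and $\gamma$.

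(ii) $(q(1), \Omega(1))$ is a $C^{1}$ function of $(a, \gamma)$, which depends continuously on $\alpha$ in the $C^{1}$ topology.

(iii) For $(a, \gamma, \alpha) = (0, 1, 0)$ the solution is $(\ref{2.4})$.
\end{lemma}

\emph{Proof:} Set $U = yq - 2K$. Then $(\ref{2.2})$ reads
\[
\aligned
\Lambda U &= \tfrac{1}{2} \bar{\zeta} y^{2} U - (\kappa + i \re(2K + U))(2K + U) - 2 \im (K \bar{U}), \\
\Lambda \Omega &= \im (K \bar{U}).
\endaligned
\]
In terms of $\eta = y^{2}/4$ and $u = (\re U, \im U, \Omega)$, this is
\begin{equation}\label{2.5}
\partial_{\eta} u = A u + \eta^{-1} G(u, \gamma),
\end{equation}
where $G$ is a real polynomial and $A$ is the real matrix of $(U, \Omega) \mapsto (\bar{\zeta} U, 0)$. We allow $u \in \C^{3}$ and complex parameters with $|a|, |\gamma - 1| < 1$. Since $\alpha \geq 0$, we have $\| e^{-\eta A} \| \leq 1$ for $\eta \geq 0$.

There is a unique formal solution $\sum_{k \geq 0} (U_{k}, \Omega_{k}) \eta^{-k}$ with $(U_{0}, \Omega_{0}) = (0, a)$. Indeed, the first equation determines $U_{k}$ from the earlier coefficients. The second then determines $k \Omega_{k}$, because $U_{0} = 0$. The coefficients are polynomials in $a$ and $\gamma$.

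Let $C_{0}$ be a Lipschitz constant for $G$ on $|u| \leq 2$, and let $N > 2 C_{0}$. Take a partial sum $u^{N}$ so long that $\epsilon_{N} = A u^{N} + \eta^{-1} G(u^{N}) - \partial_{\eta} u^{N}$ is $O(\eta^{-N - 1})$. Then $u^{N} + v$ solves $(\ref{2.5})$ if
\begin{equation}\label{2.6}
v(\eta) = -\int_{\eta}^{\infty} e^{(\eta - \eta') A} \Big[ \frac{G(u^{N} + v) - G(u^{N})}{\eta'} + \epsilon_{N} \Big] d\eta'.
\end{equation}
For $\eta_{N}$ large, the right side is a contraction, with constant $C_{0}/N$, on a ball in the norm $\sup_{\eta \geq \eta_{N}} \eta^{N} |v|$. All bounds are uniform in the parameters. The Picard iterates are holomorphic in $(a, \gamma)$, and continuous in $(a, \gamma, \alpha)$ by dominated convergence. So the same is true of $v(\eta)$, and Cauchy's estimates control its derivatives in $a$ and $\gamma$.

The same contraction estimate shows that two solutions in $|u| \leq 2$ which differ by $O(\eta^{-N})$, $N > 2 C_{0}$, are equal. Hence $u$ does not depend on $N$, and the formal series is its asymptotic expansion. By $(\ref{2.5})$ this expansion may be differentiated in $\eta$ any number of times, so $u$ is smooth in $1/\eta$. Uniqueness also gives (iii). Finally, solutions near $(\ref{2.4})$ extend to $y = 1$ by continuous dependence. $\Box$

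Now introduce real unknowns by
\[
q = y b - i p / y, \qquad \Omega = \omega / y^{2}, \qquad h = (\omega - 2 \kappa, \ p + 2, \ b, \ \gamma - 1).
\]
When $\zeta = i$, $(\ref{2.2})$ is equivalent to
\begin{equation}\label{2.7}
\aligned
\Lambda \omega &= (2 + p) \omega + \gamma y^{4} b, \\
\Lambda p &= -\kappa p - \omega + y^{4} (b^{2} + b/2), \\
\Lambda b &= -(n + p) b - \gamma - p/2.
\endaligned
\end{equation}
The solution $(\ref{2.4})$ is $h = 0$. For $y \leq 1$ we have
\begin{equation}\label{2.8}
\Lambda h = (A_{0} + y^{4} A_{1}) h + O(|h|^{2}),
\end{equation}
where the linear part is
\begin{equation}\label{2.9}
\aligned
\Lambda h_{1} &= 2 \kappa h_{2} + y^{4} h_{3}, & \Lambda h_{2} &= -h_{1} - \kappa h_{2} + \tfrac{1}{2} y^{4} h_{3}, \\
\Lambda h_{3} &= -\tfrac{1}{2} h_{2} - \kappa h_{3} - h_{4}, \qquad & \Lambda h_{4} &= 0.
\endaligned
\end{equation}
The eigenvalues of $A_{0}$ are
\[
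0, \qquad -\kappa, \qquad \lambda_{\pm} = -\delta \pm i \nu, \qquad \text{where } \delta = \tfrac{\kappa}{2}, \quad \nu = \tfrac{1}{2} \sqrt{\kappa (8 - \kappa)} > 0.
\]
This is where $3 \leq n \leq 9$ is used. Normalize the eigenvectors $e_{\lambda}$ to have third component $1$. Then $e_{0} = (0, 0, 1, -\kappa)$, $e_{-\kappa} = (0, 0, 1, 0)$, and $e_{\lambda_{\pm}}$ have fourth component $0$.

For $\lambda \in \{ 0, \lambda_{+}, \lambda_{-} \}$ the Frobenius method gives a solution $E_{\lambda} = y^{\lambda} (e_{\lambda} + O(y^{4}))$ of $(\ref{2.9})$, with $y^{-\lambda} E_{\lambda}$ entire in $y^{4}$. Write $E_{\pm} = E_{\lambda_{\pm}}$, so that $E_{-} = \overline{E_{+}}$. A fourth solution is asymptotic to $y^{-\kappa} e_{-\kappa}$ as $y \rightarrow 0$.

Let $\mathcal T$ be the real span of the derivatives in $a$ and $\gamma$ of the exterior solutions $h$, taken at $(a, \gamma, \alpha) = (0, 1, 0)$. It consists of solutions of $(\ref{2.9})$. It is two dimensional, since the $\gamma$ derivative has $h_{4} = 1$, while the $a$ derivative has $h_{4} = 0$ and $y^{2} h_{3} \rightarrow 2$.

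\begin{lemma}[Transversality]\label{l2.3}
$\mathcal T$ contains neither $E_{0}$ nor $\re (c E_{+})$ for any $c \in \C \setminus \{ 0 \}$.
\end{lemma}

\emph{Proof:} Eliminating $h_{1}$ and $h_{2}$ from $(\ref{2.9})$ gives
\[
(\Lambda^{2} + \kappa \Lambda + 2 \kappa)(\Lambda + \kappa) h_{3} + \tfrac{1}{4} y^{4} (\Lambda + 2) h_{3} = -2 \kappa h_{4}.
\]
Reading off the recursion for the power series, the third component of $E_{\lambda}$ is
\[
y^{\lambda} \, {}_{2}F_{3}(a_{1}, a_{2}; b_{1}, b_{2}, b_{3}; -y^{4}/64),
\]
where $a_{1} = 1$, $a_{2} = \frac{\lambda + 2}{4}$, and the $b_{j}$ are the numbers $1 + \frac{\lambda - \lambda'}{4}$ for $\lambda' = -\kappa, \lambda_{+}, \lambda_{-}$. None of these parameters is a nonpositive integer, and $a_{1} - a_{2}$ is not an integer.

In this situation the classical expansion \cite[\S 16.11(ii)]{DLMF} states that, as $x \rightarrow +\infty$,
\[
\frac{\prod \Gamma(a_{j})}{\prod \Gamma(b_{j})} \, {}_{2}F_{3}(a; b; -x^{2}) = H(x) + \pi^{-1/2} x^{\vartheta} \Big( \cos \big( 2x + \tfrac{\pi \vartheta}{2} \big) + O(x^{-1}) \Big).
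\]
Here $\Gamma(\cdot)$ is the gamma function, $\vartheta = \sum a_{j} - \sum b_{j} + \frac{1}{2}$, and $H$ is a finite linear combination of powers $x^{-2 a_{j} - 2k}$. For our parameters $\vartheta = -\frac{n + \lambda}{2}$. So up to a finite linear combination of powers of $y$, the third component of $E_{\lambda}$ is
\begin{equation}\label{2.10}
C_{\lambda} y^{-n} \cos \Big( \frac{y^{2}}{4} - \frac{\pi (n + \lambda)}{4} \Big) + O(y^{-n - 2}), \qquad C_{\lambda} \neq 0.
\end{equation}
The phases for $\lambda_{+}$ and $\lambda_{-}$ differ by $i \pi \nu / 2 \notin \pi \mathbf{Z}$, so these two cosines are linearly independent. Thus the third components of $E_{0}$ and of $\re (c E_{+})$ each contain $y^{-n}$ times a nonzero sinusoid in $y^{2}/4$. By lemma $\ref{l2.2}$(i), the third component of an element of $\mathcal T$ has a full expansion in powers of $y^{-2}$, so it contains no such term. $\Box$

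Near the origin we use the Briot--Bouquet theorem, see for example \cite{GT}. Suppose that $F$ is analytic, $F(0, u_{0}) = 0$, and no eigenvalue of $\partial_{u} F(0, u_{0})$ is a positive integer. Then $y u' = F(y, u)$ has a unique analytic solution with $u(0) = u_{0}$, and this solution depends analytically on any parameters on which $F$ and $u_{0}$ do.

For $(\ref{2.2})$ the eigenvalues are $0, 1 - n, 1 - n$. So for $\mu > 0$ there is a unique analytic solution with
\[
q(0) = 0, \qquad \Omega(0) = \mu^{-2}.
\]
We call it the interior solution. By uniqueness $q$ is odd and $\Omega$ is even.

\begin{lemma}[Interior solutions]\label{l2.4}
Let $\zeta = i$. There is $c_{\ast} \in \C \setminus \{ 0 \}$ with the following property. Fix $\Theta > 0$ and let $\gamma = 1 - \kappa \theta \mu^{\delta}$, $|\theta| \leq \Theta$. For small $\mu$ the interior solution exists on $[0, 1]$, and uniformly in $\theta$ as $\mu \rightarrow 0$,
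\begin{equation}\label{2.11}
\mu^{-\delta} h(1) = \theta E_{0}(1) + 2 \re (c_{\ast} \mu^{-i \nu} E_{+}(1)) + o(1).
\end{equation}
\end{lemma}

\emph{Proof:} First consider the scale $\xi = y / \mu$. In the unknowns $(\xi^{-2} \omega, p, b)$, $(\ref{2.7})$ is a Briot--Bouquet system in $\xi$, with initial value $(1, 0, -\gamma / n)$ and eigenvalues $0, -\kappa, -n$. It is analytic in $(\mu, \gamma)$, including at $\mu = 0$. Let $h^{0}(\xi)$ be the solution for $\mu = 0$, $\gamma = 1$. It solves $(\ref{2.7})$ without the $y^{4}$ terms. Along it $\omega > 0$ and
\[
\Lambda \Big( \tfrac{1}{2} (p + 2)^{2} + \omega - 2 \kappa \log \omega \Big) = -\kappa (p + 2)^{2}.
\]
The equation for $b$ is linear. So $h^{0}$ exists for all $\xi > 0$, and by LaSalle's principle $(\omega, p) \rightarrow (2 \kappa, -2)$. By continuous dependence, $h(\mu \xi) \rightarrow h^{0}(\xi)$ for each $\xi$, uniformly in $\theta$.

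Let $\ell(h)$ be the coefficient of $e_{\lambda_{+}}$ when $h$ is expanded in the eigenbasis of $A_{0}$. It depends only on $(h_{1}, h_{2})$, and $|\ell(h)| \sim |h_{1}| + |h_{2}|$ for real $h$. Therefore
\[
\Lambda \ell(h^{0}) = \lambda_{+} \ell(h^{0}) + O(|\ell(h^{0})|^{2}).
\]
The function $\ell(h^{0})$ never vanishes, because $(\omega, p)$ is a nonconstant orbit of a planar system. It tends to zero, and hence decays like a power of $\xi$. Integrating $\Lambda \log (\xi^{-\lambda_{+}} \ell(h^{0})) = O(|\ell(h^{0})|)$ gives
\begin{equation}\label{2.12}
\xi^{-\lambda_{+}} \ell(h^{0}(\xi)) \rightarrow c_{\ast} \neq 0.
\end{equation}
Since $\Lambda h_{3}^{0} = -(\kappa + h_{2}^{0}) h_{3}^{0} - h_{2}^{0}/2$, it follows that $|h^{0}(\xi)| \lesssim \xi^{-\delta}$ for $\xi \geq 1$.

Next we carry this bound out to $y = 1$. Use the maximum norm in the eigenbasis, and let $m(y) = (y / \mu)^{\delta} |h(y)|$. The coefficient of $e_{0}$ in $h$ is the constant $\theta \mu^{\delta}$, and the other eigenvalues have real part at most $-\delta$. So by $(\ref{2.8})$ and Duhamel's formula, for $\mu \xi_{0} \leq y \leq 1$,
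\[
m(y) \leq m(\mu \xi_{0}) + \Theta + C \int_{\mu \xi_{0}}^{y} \big( r^{4} + (\mu / r)^{\delta} m(r) \big) m(r) \frac{dr}{r}.
\]
There is $m_{0}$, independent of $\xi_{0} \geq 1$, such that $m(\mu \xi_{0}) + \Theta \leq m_{0}$ once $\mu$ is small depending on $\xi_{0}$. Let $m_{1} = m_{0} e^{C + 1}$. As long as $m \leq m_{1}$, Gronwall's inequality gives $m \leq m_{0} \exp(C + 2 C m_{1} \xi_{0}^{-\delta})$, which is less than $m_{1}$ if $\xi_{0}$ is fixed large. By continuity, the solution reaches $y = 1$ and
\begin{equation}\label{2.13}
|h(y)| \leq m_{1} (\mu / y)^{\delta}, \qquad \mu \xi_{0} \leq y \leq 1.
\end{equation}

Finally, take any sequence $\mu \rightarrow 0$ with $|\theta| \leq \Theta$. By $(\ref{2.8})$ and $(\ref{2.13})$, along a subsequence $\theta \rightarrow \theta_{\ast}$, $\mu^{-i \nu} \rightarrow \omega_{\ast}$, and $\mu^{-\delta} h$ converges locally uniformly on $(0, 1]$ to a real solution $\tilde{h}$ of $(\ref{2.9})$. Since $\tilde{h} = O(y^{-\delta})$ and $\tilde{h}_{4} = -\kappa \theta_{\ast}$,
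\[
\tilde{h} = \theta_{\ast} E_{0} + 2 \re (c E_{+}), \qquad c = \lim_{y \rightarrow 0} y^{-\lambda_{+}} \ell(\tilde{h}(y)).
\]
Again by $(\ref{2.8})$ and $(\ref{2.13})$, $|\Lambda (y^{-\lambda_{+}} \ell(h))| \lesssim \mu^{\delta} (y^{4} + (\mu / y)^{\delta})$. Integrating from $\mu \xi$ to $y$, where $\xi \geq \xi_{0}$,
\[
\mu^{-\delta} y^{-\lambda_{+}} \ell(h(y)) = \mu^{-i \nu} \xi^{-\lambda_{+}} \ell(h(\mu \xi)) + O(y^{4} + \xi^{-\delta}).
\]
Let $\mu \rightarrow 0$, and then $\xi \rightarrow \infty$ and $y \rightarrow 0$. By $(\ref{2.12})$, $c = c_{\ast} \omega_{\ast}$. As the sequence was arbitrary, $(\ref{2.11})$ follows. $\Box$

\emph{Proof of theorem $\ref{t2.1}$:} Identify solutions of $(\ref{2.9})$ with their values at $y = 1$, and let $\Pi = \{ \re (c E_{+}) : c \in \C \}$. By lemma $\ref{l2.3}$, $\R^{4} = \mathcal T \oplus \Pi$, and the projection $\pi$ onto $\Pi$ along $\mathcal T$ satisfies $\pi E_{0} \neq 0$.

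By lemma $\ref{l2.2}$ and the inverse function theorem, the set of values $h(1)$ of exterior solutions contains the graph of a continuous map $g_{\alpha}$ from a fixed ball about $0$ in $\mathcal T$ to $\Pi$. Moreover $g_{0}(v) = o(|v|)$, and $g_{\alpha} \rightarrow g_{0}$ uniformly as $\alpha \rightarrow 0$. For the interior solution with parameters $\mu$, $\alpha$ and $\gamma = 1 - \kappa \theta \mu^{\delta}$, define
\[
M_{\alpha}(\theta, \mu) = \mu^{-\delta} \big[ \pi h(1) - g_{\alpha}(h(1) - \pi h(1)) \big] \in \Pi.
\]
At a zero of $M_{\alpha}$ the interior solution coincides with an exterior solution having the same $\gamma$. So it suffices to find a zero.

Choose linear coordinates on $\Pi$ in which $\pi E_{0} = (1, 0)$. By $(\ref{2.11})$,
\[
M_{0}(\theta, \mu) = \big( \theta + f_{1}(\log \mu), \ f_{2}(\log \mu) \big) + o(1),
\]
where $(f_{1}, f_{2})$ runs periodically around a nondegenerate ellipse centered at $0$. Fix $\Theta > \max |f_{1}|$. Choose small $\mu_{1} < \mu_{2}$ at which $f_{2}(\log \mu)$ takes its minimum and its maximum. On the rectangle $[-\Theta, \Theta] \times [\mu_{1}, \mu_{2}]$, the first component of $M_{0}$ has strictly opposite signs on the sides $\theta = \pm \Theta$, and the second has strictly opposite signs on the other two sides. By continuous dependence this persists for $M_{\alpha}$ when $\alpha$ is small. The Poincar\'e--Miranda theorem now gives a zero. $\Box$

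\section{Approximate solutions}
In this section and the next, $\zeta = i$. In the variable $s$, $(\ref{1.1})$ is
\begin{equation}\label{3.1}
\mathcal E(\phi) := \partial_{s} \phi + i \Delta \phi - \frac{\nabla \phi \cdot \nabla \phi}{\im \phi} = 0,
\end{equation}
where the dot product is complex bilinear. For a map $\phi = X + iY$ let
\[
\mathcal A_{\phi} w = i \Delta w - 2 Y^{-1} \nabla \phi \cdot \nabla w = i Y^{2} \nabla \cdot (Y^{-2} \nabla w) - 2 Y^{-1} \nabla X \cdot \nabla w.
\]
If $(\partial_{s} + \mathcal A_{\phi}) w = g$ and $w$ decays, integration by parts gives
\[
\frac{d}{ds} \int \frac{|w|^{2}}{Y^{2}} = \int \big( \partial_{s} Y^{-2} - 2 \nabla \cdot (Y^{-3} \nabla X) \big) |w|^{2} + 2 \re \int \frac{\bar{w} g}{Y^{2}}.
\]
Consequently, if
\begin{equation}\label{3.2}
\frac{|\partial_{s} \phi| + |\nabla^{2} \phi|}{Y} + \frac{|\nabla \phi|^{2}}{Y^{2}} \lesssim \frac{1}{s},
\end{equation}
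then there is no loss of derivatives:
\begin{equation}\label{3.3}
\Big| \frac{d}{ds} \int \frac{|w|^{2}}{Y^{2}} \Big| \lesssim \frac{1}{s} \int \frac{|w|^{2}}{Y^{2}} + \int \frac{|w| |g|}{Y^{2}}.
\end{equation}

Let $\mathcal P = ([0, \infty) \times \R^{n}) \setminus \{ (0, 0) \}$ and $\rho = (s + |z|^{2})^{1/2}$. A function on $\mathcal P$ has degree $m$ if $F(\lambda^{2} s, \lambda z) = \lambda^{m} F(s, z)$ for $\lambda > 0$. For real $m$, let $\mathcal H^{m}$ be the span of the functions $(\log \rho)^{k} F$, $k = 0, 1, 2, ...$, where $F$ has degree $m$, is smooth on $\mathcal P$, is real analytic for $s > 0$, and involves only finitely many spherical harmonics. These spaces are closed under conjugation, and
\[
\mathcal H^{m} \cdot \mathcal H^{m'} \subset \mathcal H^{m + m'}, \qquad \partial_{z_{j}} \mathcal H^{m} \subset \mathcal H^{m - 1}, \qquad \partial_{s} \mathcal H^{m} \subset \mathcal H^{m - 2}.
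\]

Let $\Phi$ be the solution given by $(\ref{2.1})$, $(\ref{2.3})$ and theorem $\ref{t2.1}$. The function $y^{-2 \gamma} \varphi$ is smooth at infinity, and its limit has positive imaginary part. Therefore $\Phi$ is smooth up to $s = 0$ away from the origin, and
\begin{equation}\label{3.4}
\Phi \in \mathcal H^{2 \gamma}, \qquad (\im \Phi)^{-1} \in \mathcal H^{-2 \gamma}, \qquad \im \Phi \sim \rho^{2 \gamma}.
\end{equation}
The linearization of $(\ref{3.1})$ on $\R^{n}$ at $\Phi$ is
\[
L w = \partial_{s} w + \mathcal A_{\Phi} w + \frac{\nabla \Phi \cdot \nabla \Phi}{(\im \Phi)^{2}} \im w.
\]

\begin{lemma}\label{l3.1}
For every real $m$, $L$ maps $\mathcal H^{m}$ onto $\mathcal H^{m - 2}$.
\end{lemma}

\emph{Proof:} Regard $w$ as $\R^{2}$ valued, so that $i$ becomes the rotation matrix $J$, and complexify. It suffices to solve the complexified equation, since we may then take real parts. We may assume that the right side is $(\log \rho)^{k} F$, where $F$ has degree $m - 2$ and is a $\C^{2}$ valued radial function times a spherical harmonic $S$ of degree $l$.

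For $\sigma \in \C$ we look for a solution of $L w_{\sigma} = \rho^{\sigma - m} F$ of the form $w_{\sigma} = s^{\sigma / 2} V(y) S$. The equation for $V$ is
\begin{equation}\label{3.5}
J \Big( V'' + \frac{n - 1}{y} V' - \frac{l(l + n - 2)}{y^{2}} V \Big) - \frac{y}{2} V' + \frac{\sigma}{2} V + B_{1} V' + B_{0} V = F_{\sigma}.
\end{equation}
Here $y^{-1} B_{1}$, $B_{0}$ and $y^{-l} F_{\sigma}$ are even and analytic, while $y B_{1}$, $y^{2} B_{0}$ and $y^{2 - \sigma} F_{\sigma}$ are smooth at infinity. The matrices $B_{0}, B_{1}$ do not depend on $\sigma$, and $F_{\sigma}$ is entire in $\sigma$.

For each $c_{0} \in \C^{2}$ the Frobenius method gives a unique solution $y^{l} \sum_{j \geq 0} c_{j} y^{2j}$ near $0$. The recursion inverts $2j(2j + 2l + n - 2) J$, so this solution is entire in $\sigma$.

For each $c_{0}' \in \C^{2}$ there is also a unique formal solution $y^{\sigma} \sum_{j \geq 0} c_{j}' y^{-2j}$, since $(\frac{\sigma}{2} - \frac{y}{2} \partial_{y}) y^{\sigma - 2j} = j y^{\sigma - 2j}$ and the other terms lower the order by two. Its coefficients are entire in $\sigma$. In the variables
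\[
u = \big( V - 2 y^{-1} J V', \ y^{-1} V' \big), \qquad \eta = y^{2}/4,
\]
the homogeneous part of $(\ref{3.5})$ is $\partial_{\eta} u = \operatorname{diag}(0, -J) u + O(\eta^{-1}) u$, locally uniformly in $\sigma$. As $e^{\eta J}$ is unitary, the argument of $(\ref{2.6})$ applies. It gives a unique solution with the prescribed expansion. This solution is entire in $\sigma$, and $y^{-\sigma} V$ is smooth at infinity, with bounds locally uniform in $\sigma$.

Matching $(V, V')$ at $y = 1$ is a $4 \times 4$ linear system for $(c_{0}, c_{0}')$ with entire coefficients. We claim that its determinant is not identically zero. If it vanishes at a real $\sigma$, then $L w = 0$ has a nonzero solution of degree $\sigma$ that is smooth on $\mathcal P$, and we may take it $\R^{2}$ valued. When $\sigma$ is very negative,
\[
\int \frac{|w|^{2}}{(\im \Phi)^{2}} dz = c \, s^{\sigma - 2 \gamma + n/2}, \qquad 0 < c < \infty.
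\]
But $\Phi$ satisfies $(\ref{3.2})$, so $(\ref{3.3})$ bounds $|\sigma - 2 \gamma + n/2|$ by a constant that depends only on $\Phi$. This proves the claim.

We thus obtain solutions $w_{\sigma}$, smooth on $\mathcal P$ and meromorphic in $\sigma$. Let $w$ be $k!$ times the coefficient of $(\sigma - m)^{k}$ in the Laurent expansion of $w_{\sigma}$ at $\sigma = m$. Then $L w = (\log \rho)^{k} F$. Write $w_{\sigma} = \rho^{\sigma - m} \tilde{w}_{\sigma}$. The function $\tilde{w}_{\sigma}$ has degree $m$ and at worst a pole at $\sigma = m$, so expanding $\rho^{\sigma - m}$ shows that $w \in \mathcal H^{m}$. $\Box$

On $\R^{d}$ let $z = x$ if $n = d$, and
\[
z = \big( x_{1}, ..., x_{n - 1}, \ (x_{n}^{2} + \cdots + x_{d}^{2})^{1/2} - 1 \big) \quad \text{if } n < d.
\]
Then $\Gamma = \{ z = 0 \}$. Write $f = \mathcal O(\rho^{m})$ if $|\partial_{s}^{j} \partial_{x}^{\beta} f| \lesssim_{j, \beta} \rho^{m - 2j - |\beta|}$ for all $j, \beta$ and small $\rho$.

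\begin{proposition}\label{p3.2}
There exist $s_{0} > 0$ and a smooth map
\[
\phi^{a} : ([0, s_{0}] \times \R^{d}) \setminus (\{ 0 \} \times \Gamma) \rightarrow \Hy,
\]
equal to $Q$ outside a compact set, such that $\phi^{a} = \Phi(s, z) + \mathcal O(\rho^{2 \gamma + 1/2})$ and
\begin{equation}\label{3.6}
\| \mathcal E(\phi^{a})(s) \|_{H^{k}(\R^{d})} \lesssim_{k, N} s^{N} \qquad \text{for all } k, N.
\end{equation}
\end{proposition}

\emph{Proof:} Near $\Gamma$, on functions of $(s, z)$, the operator $\mathcal E$ equals its $n$ dimensional version plus $i \frac{d - n}{1 + z_{n}} \partial_{z_{n}}$. Substitute a formal series $\Phi + \sum_{j \geq 1} w_{j}$ with $w_{j} \in \mathcal H^{2 \gamma + j}$, and expand $(1 + z_{n})^{-1}$ and $(\im \phi)^{-1}$ in geometric series. By $(\ref{3.4})$, the terms in $\mathcal H^{2 \gamma + j - 2}$ give an equation $L w_{j} = F_{j}$, where $F_{j}$ depends only on $\Phi, w_{1}, ..., w_{j - 1}$. Lemma $\ref{l3.1}$ solves these equations in turn. When $n = d$ we simply take $w_{j} = 0$.

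Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0, 1]$ and to $0$ on $[2, \infty)$. If $\epsilon_{j} \rightarrow 0$ fast enough, the Borel sum $\phi^{1} = \Phi + \sum_{j} \chi(\rho / \epsilon_{j}) w_{j}$ satisfies
\[
\phi^{1} - \Phi - \sum_{j < N} w_{j} = \mathcal O(\rho^{2 \gamma + N - 1/2}) \qquad \text{for all } N \geq 1.
\]
Hence $\im \phi^{1} \sim \rho^{2 \gamma}$ on a small set $\rho \leq 3 r_{0}$, and $\mathcal E(\phi^{1}) = \mathcal O(\rho^{N})$ for all $N$. For $s \leq r_{0}^{2}$ put
\[
\phi^{2} = \chi(|z| / r_{0}) \phi^{1} + (1 - \chi(|z| / r_{0})) Q.
\]
This takes values in $\Hy$, because the half plane is convex.

It remains to make the error vanish to infinite order on all of $s = 0$. On $\R^{d} \setminus \Gamma$, $(\ref{3.1})$ has a unique formal solution $\sum_{j} f_{j}(x) s^{j}$ with $f_{0} = \phi^{2}(0, \cdot)$. Each $f_{j}$ is a polynomial in $(\im f_{0})^{-1}$ and in the derivatives of the earlier coefficients and their conjugates. The Taylor coefficients of $\phi^{2}$ obey the same recursion, up to the Taylor coefficients of $\mathcal E(\phi^{2})$, which vanish to infinite order on $\Gamma$. All the quantities in the recursion grow at most polynomially at $\Gamma$. By induction,
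\[
d_{j} = f_{j} - \partial_{s}^{j} \phi^{2}(0, \cdot) / j!
\]
is smooth on $\R^{d}$, supported in $|z| \leq 2 r_{0}$, and vanishes to infinite order on $\Gamma$.

Set $\phi^{a} = \phi^{2} + \sum_{j \geq 1} \chi(s / \epsilon_{j}') s^{j} d_{j}$, with $\epsilon_{j}'$ chosen so that the sum converges in $C^{\infty}$. The sum is $\mathcal O(\rho^{N})$ for all $N$, and therefore so is $\mathcal E(\phi^{a})$. For small $s_{0}$ the map $\phi^{a}$ takes values in $\Hy$. The error $\mathcal E(\phi^{a})$ then extends to a smooth, compactly supported function on $[0, s_{0}] \times \R^{d}$ whose Taylor series in $s$ vanishes at $s = 0$. This proves $(\ref{3.6})$. $\Box$

By $(\ref{3.4})$, $Y^{a} = \im \phi^{a}$ satisfies, on $(0, s_{0}] \times \R^{d}$,
\begin{equation}\label{3.7}
s^{\gamma} \lesssim Y^{a} \lesssim 1, \qquad |\partial_{x}^{\beta} \phi^{a}| \lesssim_{\beta} s^{-|\beta|/2} Y^{a}.
\end{equation}

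\section{Energy estimates}
We now compare $\phi^{a}$ with exact solutions. The linearized flow can grow only by a power of $s$, while the error $(\ref{3.6})$ is smaller than every power.

\begin{proposition}\label{p4.1}
Let $s_{0}$ be small, and let $\phi = \phi^{a} + w$ be an $H_{Q}^{\infty}$ solution of $(\ref{3.1})$ on a subinterval of $(0, s_{0}]$, with $\| w \|_{W^{2, \infty}} \leq s^{\gamma + 1}$. Let $Y = \im \phi$ and
\[
\mathcal I_{k}(s) = \sum_{|\beta| \leq k} s^{|\beta|} \int Y^{-2} |\partial^{\beta} w|^{2} dx.
\]
For each $k \geq 2$ and $N$, there are constants independent of $\phi$ such that
\begin{equation}\label{4.1}
\mathcal I_{k}' \leq C_{k} \big( s^{-1} + s^{-N_{k}} \| w \|_{W^{2, \infty}} \big) \mathcal I_{k} + C_{k, N} s^{N}.
\end{equation}
\end{proposition}

\emph{Proof:} By $(\ref{3.7})$ we have $Y \sim Y^{a}$ and $s^{k} \| w \|_{H^{k}}^{2} \lesssim \mathcal I_{k}$. Also $\phi$ satisfies $(\ref{3.2})$, the bound on $\partial_{s} \phi$ coming from the equation. The difference solves
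\[
\partial_{s} w + i \Delta w = \frac{2 \nabla \phi^{a} \cdot \nabla w + \nabla w \cdot \nabla w}{Y} - \frac{\nabla \phi^{a} \cdot \nabla \phi^{a}}{Y Y^{a}} \im w - \mathcal E(\phi^{a}).
\]
Apply $\partial^{\beta}$ with $|\beta| \leq k$, and write each derivative of $Y$ as a derivative of $Y^{a} + \im w$. For $\beta \neq 0$, the terms with $|\beta| + 1$ derivatives on a single factor $w$ add up to $2 Y^{-1} \nabla \phi \cdot \nabla \partial^{\beta} w$. For $\beta = 0$ they differ from this by $Y^{-1} \nabla w \cdot \nabla w$. Therefore
\[
(\partial_{s} + \mathcal A_{\phi}) \partial^{\beta} w = \mathcal N_{\beta}^{(1)} + \mathcal N_{\beta}^{(2)} - \partial^{\beta} \mathcal E(\phi^{a}),
\]
where $\mathcal N_{\beta}^{(1)}$ collects the remaining terms with one factor involving $w$ in the numerator, and $\mathcal N_{\beta}^{(2)}$ those with at least two.

In $\mathcal N_{\beta}^{(1)}$, the coefficient of a derivative of $w$ or $\bar{w}$ of order $j$ is a sum of products of derivatives of $\phi^{a}$ or $Y^{a}$, each divided by $Y$ or $Y^{a}$, of total order $|\beta| + 2 - j$. So by $(\ref{3.7})$,
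\begin{equation}\label{4.2}
s^{|\beta|/2} |\mathcal N_{\beta}^{(1)}| \lesssim_{k} s^{-1} \sum_{j \leq k} s^{j/2} |\nabla^{j} w|.
\end{equation}

Each term of $\mathcal N_{\beta}^{(2)}$ has a coefficient bounded by a power of $s^{-1}$. It contains at least two derivatives of $w$ or $\bar{w}$, each of order between $0$ and $k$, and of total order at most $k + 2$. If at most one factor has order greater than two, put a factor of highest order in $L^{2}$ and the others in $L^{\infty}$. Otherwise the factors of order greater than two are derivatives of $\nabla^{2} w$ of total order at most $k - 2$, and the Gagliardo--Nirenberg inequality applies. In either case, for some $N_{k}'$,
\begin{equation}\label{4.3}
\| Y^{-1} \mathcal N_{\beta}^{(2)} \|_{L^{2}} \lesssim_{k} s^{-N_{k}'} \| w \|_{W^{2, \infty}} \| w \|_{H^{k}}.
\end{equation}
Inserting $(\ref{4.2})$, $(\ref{4.3})$ and $(\ref{3.6})$ in $(\ref{3.3})$ proves $(\ref{4.1})$. $\Box$

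We also need the standard local theory.

\begin{proposition}\label{p4.2}
There is an integer $k_{0} > \frac{d}{2} + 2$ with the following property. For $\phi_{0} \in H_{Q}^{\infty}$, $(\ref{1.1})$ has a unique maximal solution $\phi \in C^{\infty}(I; H_{Q}^{\infty})$. It extends past any finite time, in either direction, up to which $\| \phi - Q \|_{H^{k_{0}}} + \| (\im \phi)^{-1} \|_{L^{\infty}}$ is bounded.
\end{proposition}

\emph{Proof:} See \cite{DW} and \cite{McG}. The case of compact targets suffices, since every ball in $\Hy$ is isometric to a domain in a compact oriented surface. $\Box$

\emph{Proof of theorem $\ref{t1.2}$:} Take $s_{j} \searrow 0$, and let $\phi^{a} + w^{j}$ be the solution of $(\ref{3.1})$ with $w^{j}(s_{j}) = 0$. Let $M = N_{k_{0}} + \gamma + 1$, where we may assume $N_{k_{0}} \geq 0$. Suppose that
\begin{equation}\label{4.4}
\| w^{j}(s) \|_{W^{2, \infty}} \leq s^{M}
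\end{equation}
on an interval $[s_{j}, s_{\ast}]$. There $(\ref{4.1})$ gives $\mathcal I_{k_{0}}' \leq C s^{-1} \mathcal I_{k_{0}} + C_{N} s^{N}$. So for $N > C$,
\[
\mathcal I_{k_{0}}(s) \leq C_{N} \int_{0}^{s} (s / s')^{C} (s')^{N} ds' \lesssim_{N} s^{N + 1}.
\]
Since $N$ is arbitrary, Sobolev embedding gives, uniformly in $j$,
\begin{equation}\label{4.5}
\| w^{j}(s) \|_{W^{2, \infty}} \lesssim \| w^{j}(s) \|_{H^{k_{0}}} \lesssim_{N} s^{N} \qquad \text{for all } N.
\end{equation}
This improves $(\ref{4.4})$ for $s \leq T$, where $T > 0$ is small and independent of $j$. By continuity and proposition $\ref{p4.2}$, $w^{j}$ exists on $[s_{j}, T]$ and satisfies $(\ref{4.5})$ there.

Now $s^{-N_{k}} \| w^{j} \|_{W^{2, \infty}} \lesssim_{k} 1$ for every $k$. So $(\ref{4.1})$ and the same integration give
\begin{equation}\label{4.6}
\| w^{j}(s) \|_{H^{k}} \lesssim_{k, N} s^{N}, \qquad s_{j} \leq s \leq T,
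\end{equation}
for all $k$ and $N$. The equation for $w^{j}$ gives the same bounds for its $s$ derivatives. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C_{loc}^{\infty}((0, T] \times \R^{d})$ to a function $w$ that obeys these bounds. With $t = T - s$, the map $\phi = \phi^{a} + w$ is a solution of $(\ref{1.1})$ in $C^{\infty}([0, T); H_{Q}^{\infty})$. It extends smoothly to $t = T$ away from $\Gamma$.

On $\Gamma$ we have $\phi = s^{\gamma} (\varphi(0) + o(1))$. At $|z| = y \sqrt{s}$, with $y$ fixed, we have $\sqrt{s} |\psi_{x}| \rightarrow |q(y)|$. Together with $(\ref{3.7})$ and $q \not\equiv 0$, this proves $(\ref{1.6})$.

Finally let $n = d$. By $(\ref{4.6})$, $\psi_{x}$ differs from $\psi^{a} = \nabla \phi^{a} / Y^{a}$ by a function bounded in $H^{d}$. Moreover $|\nabla^{k} \psi^{a}| \lesssim_{k} |x|^{-1 - k}$, uniformly in $s$. With $\chi_{j} = \chi(2^{j} |x|)$, Bernstein's inequality gives
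\[
\| P_{j} \psi^{a} \|_{L^{2}} \lesssim \| \chi_{j} \psi^{a} \|_{L^{2}} + 2^{-jd} \| \nabla^{d} ((1 - \chi_{j}) \psi^{a}) \|_{L^{2}} \lesssim 2^{-j (\frac{d - 2}{2})},
\]
which proves $(\ref{1.7})$. $\Box$

\section{The damped flow}
Now let $\alpha > 0$. We can no longer solve backward in time, and we work instead with the equation for $\psi_{x}$. Let $\partial_{0} = \partial_{t}$, $\psi_{0} = \partial_{t} \phi / \im \phi$, and $D_{m} = \partial_{m} + i \re \psi_{m}$ for $0 \leq m \leq d$. Direct computation gives
\[
D_{m} \psi_{l} = D_{l} \psi_{m}, \qquad [D_{m}, D_{l}] = i \im (\bar{\psi}_{m} \psi_{l}).
\]
Equation $(\ref{1.8})$ says that $\psi_{0} = \zeta \sum_{l = 1}^{d} D_{l} \psi_{l}$. Therefore
\begin{equation}\label{5.1}
D_{0} \psi_{m} = \zeta \sum_{l = 1}^{d} \big( D_{l} D_{l} \psi_{m} + i \im (\bar{\psi}_{m} \psi_{l}) \psi_{l} \big), \qquad 1 \leq m \leq d.
\end{equation}
After substituting for $\psi_{0}$, this is a closed system
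\begin{equation}\label{5.2}
\partial_{t} \psi_{x} = \zeta \Delta \psi_{x} + \mathcal B_{2}(\psi_{x}, \nabla \psi_{x}) + \mathcal B_{3}(\psi_{x}, \psi_{x}, \psi_{x}),
\end{equation}
where $\mathcal B_{2}$ and $\mathcal B_{3}$ are real multilinear with constant coefficients. It commutes with the action of $O(d)$ on vector fields, and with the scaling $\psi_{x} \mapsto \lambda \psi_{x}(\lambda^{2} t, \lambda x)$.

The kernel of $e^{t \zeta \Delta}$ obeys Gaussian bounds and has $L^{1}$ norm $\alpha^{-d/2}$. By Picard iteration, $(\ref{5.2})$ is locally well-posed, with smooth dependence on the data, in the space $C_{0}^{1}$ of $C^{1}$ fields that tend to zero at infinity along with their gradients. Likewise the semilinear parabolic equation $(\ref{1.8})$ is locally well-posed in $H_{Q}^{\infty}$. Its solution continues as long as $\| \psi_{x} \|_{C^{1}}$ is bounded, because then $\psi_{0}$ is bounded, $\phi$ stays in a compact subset of $\Hy$, and $\nabla \phi$ is bounded.

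The next estimate combines the Bochner formula of \cite{ES} with the $L^{p}$ estimate used for the complex Ginzburg--Landau equation in \cite{DGL}.

\begin{proposition}\label{p5.1}
If $2 \leq p < \infty$ and $\alpha \geq 1 - \frac{2}{p}$, then $\| \psi_{x}(t) \|_{L^{p}}$ is nonincreasing along $H_{Q}^{\infty}$ solutions of $(\ref{1.8})$.
\end{proposition}

\emph{Proof:} By antisymmetry,
\[
\sum_{l, m} i \im (\bar{\psi}_{m} \psi_{l}) \bar{\psi}_{m} \psi_{l} = -\sum_{l, m} \big( \im (\bar{\psi}_{m} \psi_{l}) \big)^{2} \leq 0.
\]
Where $\psi_{x} \neq 0$ let $c_{l} = \bar{\psi}_{x} \cdot D_{l} \psi_{x} / |\psi_{x}|$, and elsewhere let $c_{l} = 0$. Pairing $(\ref{5.1})$ with $|\psi_{x}|^{p - 2} \psi_{x}$ gives
\[
\frac{1}{p} \frac{d}{dt} \int |\psi_{x}|^{p} \leq -\sum_{l} \int |\psi_{x}|^{p - 2} \big( \alpha |D_{l} \psi_{x}|^{2} + (p - 2) \re(c_{l}) \re(\zeta c_{l}) \big).
\]
Now $2 \re(c_{l}) \re(\zeta c_{l}) = \alpha |c_{l}|^{2} + \re (\zeta c_{l}^{2}) \geq -(1 - \alpha) |D_{l} \psi_{x}|^{2}$. The hypothesis is exactly $2 \alpha \geq (p - 2)(1 - \alpha)$. $\Box$

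\emph{Proof of theorem $\ref{t1.3}$:} (a) Choose $p > d$ with $\alpha \geq 1 - \frac{2}{p}$. Suppose that
\[
m(t) = \| \psi_{x}(t) \|_{L^{\infty}} + \| \nabla \psi_{x}(t) \|_{L^{\infty}}^{1/2}
\]
is unbounded as $t \nearrow T < \infty$. Take $t_{j} \nearrow T$ with $m_{j} = m(t_{j}) = \max_{[0, t_{j}]} m \rightarrow \infty$, and set
\[
\psi^{j}(t, x) = m_{j}^{-1} \psi_{x}(t_{j} + m_{j}^{-2} t, \ m_{j}^{-1} x).
\]
These solve $(\ref{5.2})$ and are bounded in $C^{1}$ for $-1 \leq t \leq 0$. By Duhamel's formula, $\psi^{j}(0)$ is bounded in $C^{1, 1/2}$. By proposition $\ref{p5.1}$, $\| \psi^{j}(0) \|_{L^{p}} \lesssim m_{j}^{d/p - 1} \rightarrow 0$. Interpolation gives $\| \psi^{j}(0) \|_{C^{1}} \rightarrow 0$, which contradicts the choice of $m_{j}$.

(b) Apply theorem $\ref{t2.1}$ with $n = d$. Let $\mathcal X \subset C_{0}^{1}$ be the real Banach space of fields of the form $g(|x|) x / |x|$, with $g$ complex valued. Its smooth, compactly supported elements form a dense subspace $\mathcal X_{c}$. The field $\psi_{\ast} = q(|x|) x / |x|$ lies in $\mathcal X$, and $(1 - t)^{-1/2} \psi_{\ast}(x / \sqrt{1 - t})$ solves $(\ref{5.2})$.

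Fix $\lambda = \frac{1}{2} \alpha^{d/2}$. For $f \in \mathcal X$ near $\psi_{\ast}$, solve $(\ref{5.2})$ with data $f$ and set
\[
(\mathcal R f)(x) = \lambda \psi_{x}(1 - \lambda^{2}, \lambda x).
\]
This is a smooth map with fixed point $\psi_{\ast}$. By Duhamel's formula, $\mathcal R'(\psi_{\ast}) = \mathcal R_{0} + \mathcal K$, where $\mathcal R_{0}$ comes from the free flow and has norm at most $\lambda \alpha^{-d/2} = \frac{1}{2}$. The lower order coefficients of the linearized equation are $O(\langle x \rangle^{-1})$. So for $\| f \|_{\mathcal X} \leq 1$, the field $\mathcal K f$ is bounded in $C^{1, 1/2}$, and $|\mathcal K f| + |\nabla \mathcal K f| \lesssim \langle x \rangle^{-1}$. Thus $\mathcal K$ is compact.

It follows that the spectrum of $\mathcal R'(\psi_{\ast})$ misses a circle about $0$ of some radius in $(\frac{1}{2}, 1)$, and that the spectral subspace $\mathcal X_{s}$ belonging to the inside of this circle has finite codimension. For a smooth map with such a spectral gap, the strong stable manifold theorem \cite[\S 5]{HPS} gives a $C^{1}$ submanifold $\mathcal W$ through $\psi_{\ast}$, tangent there to $\mathcal X_{s}$, such that for $f \in \mathcal W$ all the iterates $\mathcal R^{k} f$ are defined and converge to $\psi_{\ast}$.

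Choose a complement $\mathcal F \subset \mathcal X_{c}$ of $\mathcal X_{s}$, and take $f' \in \mathcal X_{c}$ close to $\psi_{\ast}$. By the implicit function theorem, $f' + \mathcal F$ meets $\mathcal W$. So there is a field $f = g(|x|) x / |x|$ in $\mathcal W \cap \mathcal X_{c}$. Define
\[
Y_{0}(r) = (\im Q) \exp \Big( -\int_{r}^{\infty} \im g \Big), \qquad \phi_{0}(x) = Q - \int_{|x|}^{\infty} g(r) Y_{0}(r) dr.
\]
Then $\phi_{0}$ is smooth and radial, equals $Q$ outside a ball, and satisfies $\im \phi_{0} = Y_{0} > 0$ and $\nabla \phi_{0} / \im \phi_{0} = f$.

By scaling, the solution of $(\ref{5.2})$ with data $f$ exists on $[0, 1)$, and
\[
\lambda^{k} \psi_{x}(1 - \lambda^{2k}, \lambda^{k} \, \cdot) = \mathcal R^{k} f \rightarrow \psi_{\ast}.
\]
Continuous dependence at the intermediate times gives
\[
\sqrt{1 - t} \ \psi_{x}(t, \sqrt{1 - t} \ \cdot) \rightarrow \psi_{\ast} \neq 0 \quad \text{in } C^{1} \text{ as } t \nearrow 1.
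\]
By uniqueness, this is the derivative field of the solution of $(\ref{1.8})$ with data $\phi_{0}$. That solution is therefore smooth on $[0, 1)$ and blows up at the stated rate. $\Box$

\end{document}
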